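\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\G}{\Gamma}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{assumption}[theorem]{Assumption}

\begin{document}

\begin{center}
{\Large\textbf{Cubic factor-invariant graphs and the golden mean\\[2pt] bound for connective constants}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\hrule

\begin{abstract}
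The connective constant of an infinite vertex-transitive graph is the exponential growth rate of the number of its self-avoiding walks. Grimmett and Li asked whether it is at least the golden mean for every infinite connected simple cubic vertex-transitive graph. We prove that it is, and that the infinite ladder is the only graph attaining the bound. Unless it is edge-transitive, such a graph splits into an invariant $1$-factor and an invariant $2$-factor. We either contract the $2$-factor or put suitable weights on the invariant factors, and then count walks with the help of random spanning trees. We also show that the connective constant of an infinite connected simple vertex-transitive graph of valency $d$ is $(1-o(1))d$.
\end{abstract}

\hrule

\section{Introduction}
\label{sec:intro}

All our graphs are simple, undirected, locally finite and connected. The remaining terminology is fixed in Section~\ref{sec:prelim}.

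Let $\G$ be an infinite vertex-transitive graph and let $\sigma_n$ be the number of self-avoiding walks of length $n$ starting at a given vertex. Hammersley~\cite{Ham57} showed that the limit $\mu(\G)=\lim \sigma_n^{1/n}$ exists. It is called the {\em connective constant} of $\G$, and its value is known for few graphs. Among the cubic ones, it equals $2$ for the tree, $\sqrt{2+\sqrt2}$ for the hexagonal lattice~\cite{DumSmi12}, and the golden mean $\phi=(1+\sqrt5)/2$ for the {\em ladder} $\ZZ\,\square\,K_2$ (see~\cite{AlmJan90}). This paper is about the following problem of Grimmett and Li~\cite{GriLi15,GriLi20}.

\begin{problem}
\label{pro:main}
Does $\mu(\G)\ge\phi$ hold for every infinite cubic vertex-transitive graph $\G$?
\end{problem}

It was proved in~\cite{GriLi15} that $\mu(\G)\ge\sqrt{d-1}$ for infinite vertex-transitive graphs of valency $d$. For $d=3$ this gives $\sqrt2$, and we know of no better bound valid for all graphs in Problem~\ref{pro:main}. The effect on $\mu$ of replacing vertices by triangles was determined in~\cite{GriLi13}, where $\phi$ appears as a fixed point. In~\cite{GriLi20} the problem was answered affirmatively for several families, including Cayley graphs of groups with positive first Betti number, two-ended Cayley graphs and topologically locally finite planar graphs. The same paper gives bounds weaker than $\phi$ for the graphs of girth $3$ and $4$.

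Our approach is organized around an idea from the work of Alspach and \v Sparl~\cite{AlsSpa23} on finite cubic graphs. A cubic vertex-transitive graph which is not edge-transitive is {\em factor-invariant}, in the sense that its automorphism group preserves a partition of the edges into a $1$-factor and a $2$-factor $\cC$. Alspach and \v Sparl study such graphs through the quotient with respect to $\cC$, and control them by an automorphism that rotates a member of $\cC$ by two steps. We use their argument, carried over to infinite graphs, when the girth is at most $5$. The ladder then appears as the infinite analogue of their bialternating cycle quotient type. For larger girth the invariant factors play another role: they can be given different weights without destroying vertex transitivity.

The counting itself rests on two known facts about random spanning trees. By the transfer current theorem of Burton and Pemantle~\cite{BurPem93}, the probability that the tree contains a given path is a Gram determinant. By a result of Benjamini, Lyons, Peres and Schramm~\cite{BLPS01}, the expected valency in the wired spanning forest of a transitive graph is $2$. The tree always contains a long path starting at a given vertex. So if the individual paths are unlikely, there must be many of them. We show that the weights can be chosen so that this argument gives more than $\phi$.

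Our main results are as follows. We solve Problem~\ref{pro:main} in the affirmative, and show that every graph other than the ladder has connective constant at least $\phi+\varepsilon$ for an absolute $\varepsilon>0$ (see Theorem~\ref{the:main}). We also replace the bound $\sqrt{d-1}$ by the asymptotically optimal $(1-o(1))d$ (see Theorem~\ref{the:large}). The numerical part of the proof consists of evaluating explicit expressions at a few points, all of which are listed.

\section{Preliminaries}
\label{sec:prelim}

Throughout, $\G$ is an infinite vertex-transitive graph with vertex set $V$ and a fixed vertex $o$. We write walks as sequences of arcs and let $\cW_n$ be the set of self-avoiding walks of length $n$ starting at $o$, so that $\sigma_n=|\cW_n|$. Logarithms are natural.

A {\em weighting} of $\G$ is a positive $\Aut(\G)$-invariant function $c$ on its edges. Let $\cH$ be the real Hilbert space spanned by unit vectors $\chi_e$, one for each arc $e$, where reversing an arc changes the sign of its vector and different edges give orthogonal vectors. Given a weighting, define the bounded operator $\nabla\colon\ell^2(V)\to\cH$ by
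$$
\la\nabla f,\chi_{uv}\ra=\sqrt{c(uv)}\,\bigl(f(u)-f(v)\bigr).
$$
Let $\cS$ be the closure of its image, let $\Pi$ be the orthogonal projection onto $\cS$, and put
$$
\xi_e=\Pi\chi_e\qquad\text{and}\qquad m(e)=\|\xi_e\|^2\le 1 .
$$
Then $\la\xi_e,\nabla f\ra=\la\chi_e,\nabla f\ra$ for all $f$. If $1_v$ is the indicator function of a vertex $v$, then
\begin{equation}
\label{eq:star}
\nabla 1_v=\sum_e\sqrt{c(e)}\,\chi_e=\sum_e\sqrt{c(e)}\,\xi_e,
\end{equation}
where the sums run over the arcs leaving $v$.

We let $D(e_1,\ldots,e_n)$ be the Gram determinant of $\xi_{e_1},\ldots,\xi_{e_n}$. It does not depend on the orientations of the arcs. It equals the product, over all $t$, of the squared distance of $\xi_{e_t}$ from the span of its predecessors. Omitting some of the predecessors in any of these factors thus gives an upper bound.

\begin{lemma}
\label{le:cover}
For every weighting and every $n\ge1$ we have $\sum_{\gamma\in\cW_n}D(\gamma)\ge1$.
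\end{lemma}

\begin{proof}
Let $B$ be the ball of radius $r\ge n$ around $o$. Identify all vertices outside $B$ to a single vertex and delete the loops. In the resulting finite multigraph choose a spanning tree with probability proportional to the product of the weights of its edges. The transfer current theorem (\cite{BurPem93}, see also \cite[Section~4.2]{LyoPer16}) states that this tree contains given distinct edges $e_1,\ldots,e_n$ with probability $\det(\la\Pi_r\chi_{e_i},\chi_{e_j}\ra)_{i,j}$, where $\Pi_r$ is the orthogonal projection onto the span of $\{\nabla1_v\colon v\in B\}$.

The tree contains a path from $o$ to the new vertex, and the first $n$ edges of this path form a member of $\cW_n$. The sum of these determinants over $\cW_n$ is therefore at least $1$. As $r\to\infty$ the projections $\Pi_r$ converge strongly to $\Pi$, and the claim follows.
\end{proof}

The first part of the next lemma is the result on expected valency from~\cite{BLPS01}. We include a proof, as its notation is needed again in Section~\ref{sec:large}.

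\begin{lemma}
\label{le:sum}
For every weighting the sum of $m(e)$ over the edges at a vertex is $2$. Moreover, $m(e)$ depends continuously on the weighting.
\end{lemma}

\begin{proof}
Let $\Lambda=\nabla^*\nabla$ be the weighted Laplacian, and for $\lambda>0$ let $G_\lambda=(\Lambda+\lambda)^{-1}$. Since $\G$ is infinite and connected, $\Lambda$ has trivial kernel in $\ell^2(V)$. By the spectral theorem,
\begin{equation}
\label{eq:limits}
\Lambda G_\lambda\to I\quad\text{and}\quad\nabla G_\lambda\nabla^*\to\Pi\quad\text{strongly as }\lambda\to0 .
\end{equation}
By vertex transitivity $G_\lambda$ has constant diagonal, and so
$$
m(vu)=\lim_{\lambda\to0}2c(vu)\bigl(G_\lambda(v,v)-G_\lambda(u,v)\bigr).
$$
Summing over the neighbors $u$ of $v$ gives $\lim 2(\Lambda G_\lambda)(v,v)=2$.

Next, $m(uv)/c(uv)$ is the supremum of $(f(u)-f(v))^2/\|\nabla f\|^2$ over all nonzero $f$. If every weight changes by a factor between $1/a$ and $a$, then so does this supremum. This proves continuity.
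\end{proof}

\section{Balancing the invariant factors}
\label{sec:balance}

In this and the next two sections $\G$ is cubic. Let $e_1,e_2,e_3$ be the arcs leaving $o$. A weighting is determined by the triple $\nu=(\nu_1,\nu_2,\nu_3)$, where $\nu_i=c(e_i)$. Any positive triple can occur, provided that $\nu_i=\nu_j$ whenever $e_i$ and $e_j$ belong to the same edge orbit. We normalize so that $\nu_1+\nu_2+\nu_3=1$ and write $m_i=m(e_i)$. Whenever the indices $i,j,k$ appear together, they are $1,2,3$ in some order.

\begin{lemma}
\label{le:vertex}
Let $q_i=1-m_i$ and $W_{ij}=(\nu_iq_i+\nu_jq_j-\nu_kq_k)/2$. Then the following hold.
\begin{itemize}
\item[(i)] For real $\eta_1,\eta_2,\eta_3$, the squared distance of $\sum_i\eta_i\sqrt{\nu_i}\,\chi_{e_i}$ from $\cS$ is $\sum_{i<j}W_{ij}(\eta_i-\eta_j)^2$.
\item[(ii)] $0<D(e_i,e_j)\le q_k+\nu_k/4$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $M$ be the symmetric $3\times3$ matrix with entries $\la(I-\Pi)\chi_{e_i},\chi_{e_j}\ra$. Its diagonal entries are the $q_i$, so its trace is $1$ by Lemma~\ref{le:sum}. By~\eqref{eq:star} it annihilates the unit vector $w=(\sqrt{\nu_i})_i$. The matrix $(\sqrt{\nu_i\nu_j}M_{ij})$ thus has zero row sums and diagonal entries $\nu_iq_i$. Its other entries are therefore $-W_{ij}$, which gives~(i).

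Let $\lambda_1,\lambda_2$ be the eigenvalues of $M$ on $w^\perp$. Their sum is $1$ and the adjugate of $M$ is $\lambda_1\lambda_2ww^T$. Hence $q_iq_j-M_{ij}^2=\lambda_1\lambda_2\nu_k\le\nu_k/4$. Since $D(e_i,e_j)=m_im_j-M_{ij}^2$ and $m_im_j=q_k+q_iq_j$, the upper bound in~(ii) follows. Finally, taking inner products with $\nabla1_u$ for the neighbors $u$ of $o$ shows that $\xi_{e_i}$ and $\xi_{e_j}$ are linearly independent.
\end{proof}

We say that a weighting is {\em balanced} if
\begin{equation}
\label{eq:balanced}
m_i=\frac{8+6\nu_i}{15}\qquad\text{for }i=1,2,3 .
\end{equation}
This condition is chosen so that the three ways of passing through a vertex contribute nearly equally to the estimates of Section~\ref{sec:count}. For a balanced weighting a direct substitution gives
\begin{equation}
\label{eq:W}
W_{ij}=\frac{1-2\nu_k}{30}+\frac{2\nu_i\nu_j}{5}.
\end{equation}
We let $K$ be the convex hull of the twelve triples obtained by permuting the coordinates of
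$$
A=(0.462,\,0.296,\,0.242)\qquad\text{and}\qquad B=(0.43,\,0.35,\,0.22).
$$

\begin{proposition}
\label{pro:balance}
If $\G$ is edge-transitive or has girth at least $6$, then it has a balanced weighting with $\nu\in K$.
\end{proposition}

\begin{proof}
If $\G$ is edge-transitive, then $\nu=(\frac13,\frac13,\frac13)$ lies in $K$ and is balanced by Lemma~\ref{le:sum}. Suppose then that $\G$ has no cycle of length less than $6$, so that the ball of radius $2$ around $o$ induces a tree.

Consider any weighting. Let $u_i$ be the head of $e_i$. Denote its two neighbors other than $o$ by $u_{ij}$, $j\ne i$, in such a way that $u_iu_{ij}$ has weight $\nu_j$. Given numbers $\eta_i\neq0$, $a_i$ and $b_{ij}$, let $f(u_i)=-\mathrm{sgn}(\eta_i)a_i$ and $f(u_{ij})=-\mathrm{sgn}(\eta_i)b_{ij}$, and let $f$ vanish elsewhere. Computing the distance between $\nabla f\in\cS$ and the vector from Lemma~\ref{le:vertex}~(i) we obtain
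\begin{equation}
\label{eq:test}
\sum_{i<j}W_{ij}(\eta_i-\eta_j)^2\le\sum_i\Bigl(\nu_i(|\eta_i|-a_i)^2+\sum_{j\ne i}\bigl(\nu_j(a_i-b_{ij})^2+(1-\nu_j)b_{ij}^2\bigr)\Bigr).
\end{equation}
We use the following three choices. The last column is the right-hand side of~\eqref{eq:test}.
$$
\begin{array}{c||c|c|c|c}
 & \eta_1,\eta_2,\eta_3 & a_1,a_2,a_3 & b_{12},b_{13},b_{21},b_{23},b_{31},b_{32} & \\ \hline
\mathrm{I} & 61,-39,-39 & 33,15,15 & 9,9,7,4,7,4 & 1106\nu_1+1468\nu_2+1468\nu_3\\
\mathrm{II} & 100,-80,-40 & 53,34,13 & 17,12,15,8,6,4 & 3132\nu_1+3962\nu_2+3652\nu_3\\
\mathrm{III} & 100,-97,-9 & 50,46,3 & 19,11,18,10,1,1 & 3871\nu_1+4112\nu_2+3540\nu_3
\end{array}
$$

We first find a balanced weighting. Let $\Delta$ be the set of normalized weightings with all $\nu_i\le0.462$. All their coordinates are at least $0.076$, so $\Delta$ is a nonempty compact convex set. For $\nu\in\Delta$ put $r_i(\nu)=(8+6\nu_i)/15-m_i$. By Lemma~\ref{le:sum} the vector $r(\nu)$ is continuous in $\nu$ and has sum $0$. Its coordinates agree on edges from the same orbit. If $\nu_1=0.462$, then choice~I gives $10^4\nu_1q_1\le1300.76$, whence $m_1>0.7184$ and $r_1(\nu)<0$. By symmetry, $r_i(\nu)<0$ whenever $\nu_i=0.462$. Consequently, for each $\nu\in\Delta$ we have $\nu+t\,r(\nu)\in\Delta$ for all small $t>0$.

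By Brouwer's fixed point theorem there is a $\nu\in\Delta$ which is itself the point of $\Delta$ nearest to $\nu+r(\nu)$. By the previous sentence this forces $r(\nu)=0$, so $\nu$ is balanced.

It remains to prove that $\nu\in K$. We may assume $\nu_1\ge\nu_2\ge\nu_3$. Then $\nu$ lies in the triangle with vertices
$$
O=(\tfrac13,\tfrac13,\tfrac13),\qquad A'=(0.462,\,0.269,\,0.269),\qquad C=(0.462,\,0.462,\,0.076).
$$
Put $B'=(0.39,0.39,0.22)$. The triangle is the union of the pentagon $OA'ABB'$, which lies in $K$, and the triangles $ABC$ and $BB'C$. Substitute~\eqref{eq:W} into~\eqref{eq:test}. Since
$$
\sum_{i<j}\nu_i\nu_j(\eta_i-\eta_j)^2=\sum_i\nu_i\eta_i^2-\Bigl(\sum_i\nu_i\eta_i\Bigr)^2,
$$
the left-hand side becomes a concave function of $\nu$, while the right-hand side is linear. Their values, to one decimal place, are as follows.
$$
\begin{array}{c||ccc|ccc}
 & \mathrm{II},\,A & \mathrm{II},\,B & \mathrm{II},\,C & \mathrm{III},\,B & \mathrm{III},\,B' & \mathrm{III},\,C\\ \hline
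\text{left} & 3522.6 & 3549.7 & 4033.5 & 3903.8 & 3903.0 & 4735.8\\
\text{right} & 3503.5 & 3536.9 & 3555.0 & 3882.5 & 3892.2 & 3957.2
\end{array}
$$
By concavity, \eqref{eq:test} fails throughout $ABC$ for choice~II and throughout $BB'C$ for choice~III. Therefore $\nu$ lies in the pentagon.
\end{proof}

\section{Counting walks in the balanced case}
\label{sec:count}

We record the setting of this section. Note that it involves no condition on the girth.

\begin{assumption}
\label{assump}
The infinite cubic vertex-transitive graph $\G$ carries a balanced weighting with $\nu\in K$. In particular, $0.22\le\nu_i\le0.462$ and $\nu_i/\nu_j\le43/22$ for all $i$ and $j$.
\end{assumption}

For adjacent edges $e$ and $f$ put $s(e,f)=D(e,f)/\sqrt{m(e)m(f)}$. For a walk $(e,f,g)$ without backtracking, project $\xi_e$ and $\xi_g$ onto the orthogonal complement of $\xi_f$. We let $\pi(e,f,g)$ be the absolute value of the cosine of the angle between these two projections. It is unchanged when the walk is reversed. The squared distance of $\xi_g$ from the span of $\xi_e$ and $\xi_f$ equals $(1-\pi(e,f,g)^2)D(f,g)/m(f)$. Hence for $\gamma=(f_1,\ldots,f_n)\in\cW_n$ with $n\ge2$,
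\begin{equation}
\label{eq:product}
D(\gamma)\le\prod_{t=1}^{n-1}s(f_t,f_{t+1})\cdot\exp\Bigl(-\sum_{t=2}^{n-1}\pi(f_{t-1},f_t,f_{t+1})^2\Bigr).
\end{equation}
In an edge-transitive graph $s(e,f)=5/8$, which is slightly larger than $1/\phi$. We thus need the second factor in~\eqref{eq:product}. The point is that $\pi$ cannot be small for both continuations of a path.

To make this precise define
\begin{align*}
P_k&=\frac{28-9\nu_k}{60}, & L_{ij}&=0.03121-0.06\,\nu_k+0.2\Bigl(\frac{\nu_i-\nu_j}{2}\Bigr)^2,\\
N_j&=\frac{0.4}{\nu_j}-0.35, & S_{ij}&=0.1516-0.255\,\nu_k-0.41\Bigl(\frac{\nu_i-\nu_j}{2}\Bigr)^2 .
\end{align*}
Note that $N_j$ and $S_{ij}$ are positive on $K$. By Lemma~\ref{le:vertex}~(ii) and~\eqref{eq:balanced}, adjacent edges $e,f$ of weights $\nu_i,\nu_j$ satisfy $D(e,f)\le P_k$.

\begin{lemma}
\label{le:bounds}
Under Assumption~\ref{assump} the following hold:
\begin{itemize}
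\itemsep=0pt
\item[(i)] $\log\bigl(\phi P_k/\sqrt{m_im_j}\bigr)\le L_{ij}$;
\item[(ii)] $m_im_j/P_k-1\ge S_{ij}$;
\item[(iii)] $(\nu_iP_k+\nu_kP_i)/\nu_j\le N_j$;
\item[(iv)] $\nu_iP_k\le0.68(\nu_iP_k+\nu_kP_i)$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $z=\nu_k$, $\delta=(\nu_i-\nu_j)/2$ and $\bar m=(11-3z)/15=\frac43P_k+\frac19$. Then $m_im_j=\bar m^2-0.16\delta^2>0.4$ and $P_k>0.397$.

(i) The derivative of $\log(P_k/\bar m)$ with respect to $z$ is $-15/((28-9z)(11-3z))$, so this function is concave. Its tangent at $z=1/3$ gives
$$
\log(\phi P_k/\bar m)\le\log(5\phi/8)-0.06(z-\tfrac13)\le0.03121-0.06z .
$$
Moreover, $\frac12\log(\bar m^2/(m_im_j))\le0.08\delta^2/(m_im_j)\le0.2\delta^2$.

(ii) Since $1/P_k\ge5-6.25P_k$, we have
$$
\frac{\bar m^2}{P_k}=\frac{16P_k}{9}+\frac8{27}+\frac1{81P_k}\ge\frac{29+137.75P_k}{81}\ge1.1516-0.255z .
$$
It remains to note that $0.16/P_k<0.41$.

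(iii) The claim is equivalent to $18\nu_i\nu_k+7\nu_j\ge4$. From $(\nu_i-0.22)(\nu_k-0.22)\ge0$ we get $\nu_i\nu_k\ge0.22(0.78-\nu_j)$, which suffices when $\nu_j\ge1/3$. From $(0.462-\nu_i)(0.462-\nu_k)\ge0$ we get $\nu_i\nu_k\ge0.462(0.538-\nu_j)$, which suffices when $\nu_j\le1/3$.

(iv) The claim is equivalent to $224\nu_i/\nu_k+81\nu_i\le476$. This follows from $\nu_i/\nu_k\le43/22$ and $\nu_i\le0.462$.
\end{proof}

\begin{lemma}
\label{le:two}
Let $\alpha_1,\alpha_2,S>0$ and $N=\alpha_1^2+\alpha_2^2$, and suppose that $\alpha_1^2,\alpha_2^2\le0.68N$. If $\alpha_1\pi_1+\alpha_2\pi_2\ge\sqrt S$, then
$$
\log\bigl(e^{-24\pi_1^2}+e^{-24\pi_2^2}\bigr)\le e^{-33S/N}.
$$
\end{lemma}

\begin{proof}
Let $t=e^{-24\pi_1^2}/(e^{-24\pi_1^2}+e^{-24\pi_2^2})$. By symmetry we may assume $t\le1/2$. The left-hand side equals $H(t)-24(t\pi_1^2+(1-t)\pi_2^2)$, where $H(t)=-t\log t-(1-t)\log(1-t)$. Put $\tau=5t^2/4$ and $u=t(1-\tau)$. By the Cauchy--Schwarz inequality,
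$$
t\pi_1^2+(1-t)\pi_2^2\ge\frac{S\,t(1-t)}{\alpha_1^2(1-t)+\alpha_2^2t}\ge\frac SN\cdot\frac{t(1-t)}{0.68-0.36t}\ge\frac SN\cdot\frac{11u}{8}.
$$
The last step amounts to $0.065-0.505t+1.16875t^2-0.61875t^3\ge0$. This polynomial is convex on $[0,1/2]$. At $t=0.28$ its value exceeds $0.0016$ and its derivative lies in $(0,0.004)$, so it is indeed positive on this interval.

Next, for $0\le x<1$ we have $-(1-x)\log(1-x)=x-\sum_{l\ge2}x^l/(l(l-1))$. Therefore $H(t)\le-t\log t+t-t^2/2-t^3/6$. As $\tau\le5/16$, the same series gives $(1-\tau)(1-\log(1-\tau))\ge1-0.6\tau^2$. Using $-t\log t\le1/e$ we find that
$$
u(1-\log u)-H(t)\ge t^2\Bigl(\frac12-\frac5{4e}+\frac t6-\frac{15t^3}{16}\Bigr)\ge t^2\Bigl(0.04-\frac{13t}{192}\Bigr)>0 .
$$
With $y=33S/N$, the quantity we are estimating is thus at most $u(1-\log u)-uy$. The maximum of this expression over $u>0$ is $e^{-y}$.
\end{proof}

Define $\psi(y)=e^{-y}$ for $y\ge1$ and $\psi(y)=(1-\log y)/e$ for $0<y\le1$. The function $x\mapsto\exp(-e^{-x})$ is convex for $x\le0$ and concave for $x\ge0$, and its tangent at $0$ is $(1+x)/e$. It follows that $\psi(y)\ge e^{-y}$ and that $x\mapsto\psi(e^{-x})$ is increasing and convex. For adjacent edges $e$ and $f$ of weights $\nu_i$ and $\nu_j$, respectively, we set
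$$
b(e,f)=\psi(33S_{ij}/N_j).
$$

\begin{lemma}
\label{le:continue}
Under Assumption~\ref{assump}, let $(e,f)$ be a path of length $2$. Let $g_1,g_2$ be the arcs leaving the head of $f$ other than the reverse of $f$. Then
$$
e^{-24\pi(e,f,g_1)^2}+e^{-24\pi(e,f,g_2)^2}\le e^{b(e,f)} .
$$
\end{lemma}

\begin{proof}
Let $e,f,g_1,g_2$ have weights $\nu_i,\nu_j,\nu_i,\nu_k$, and let $v$ be the head of $f$. Let a prime denote the projection onto the orthogonal complement of $\xi_f$. Since $v$ is not an end of $e$, we have $\la\nabla1_v,\xi_e\ra=0$, while $\la\nabla1_v,\xi_f\ra=-\sqrt{\nu_j}$. Taking the inner product of~\eqref{eq:star} with $\xi_e'$ gives
$$
\sqrt{\nu_i}\,\la\xi'_{g_1},\xi'_e\ra+\sqrt{\nu_k}\,\la\xi'_{g_2},\xi'_e\ra=\sqrt{\nu_j}\,\la\xi_e,\xi_f\ra/m_j .
$$
For $g\in\{e,g_1,g_2\}$ we have $\|\xi'_g\|^2=D(f,g)/m_j$. Moreover, $D(f,g_1)\le P_k$ and $D(f,g_2)\le P_i$. Therefore
$$
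\sqrt{\frac{\nu_iP_k}{\nu_j}}\,\pi(e,f,g_1)+\sqrt{\frac{\nu_kP_i}{\nu_j}}\,\pi(e,f,g_2)\ge\frac{|\la\xi_e,\xi_f\ra|}{\sqrt{D(e,f)}}=\sqrt{\frac{m_im_j}{D(e,f)}-1}\ge\sqrt{S_{ij}},
$$
the last step by Lemma~\ref{le:bounds}~(ii). Now apply Lemma~\ref{le:two}, using Lemma~\ref{le:bounds}~(iii) and~(iv).
\end{proof}

\begin{lemma}
\label{le:turn}
Under Assumption~\ref{assump}, any two adjacent edges $e$ and $f$ satisfy
$$
48\log(\phi\,s(e,f))+b(e,f)+b(f,e)\le0.94 .
$$
\end{lemma}

\begin{proof}
Let the weights be $\nu_i$ and $\nu_j$, and put $y_i=33S_{ij}/N_i$ and $y_j=33S_{ij}/N_j$. By Lemma~\ref{le:bounds}~(i) the left-hand side is at most
$$
F(\nu)=48L_{ij}+\psi(y_i)+\psi(y_j).
$$
On $K$ the function $L_{ij}$ is convex, and $S_{ij}$ is positive and concave. The function $\log N_j$ is convex, since its second derivative with respect to $\nu_j$ is $\nu_j^{-2}-(8/7-\nu_j)^{-2}>0$. Hence $-\log y_i$ and $-\log y_j$ are convex, and so is $F$. It thus suffices to consider the twelve triples defining $K$, and the symmetry in $i$ and $j$ leaves six.
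$$
\begin{array}{ccc||c|c|c|c}
\nu_i & \nu_j & \nu_k & 48L_{ij}< & y_i> & y_j> & F<\\ \hline
0.296 & 0.242 & 0.462 & 0.1746 & 1.103 & 0.848 & 0.936\\
0.462 & 0.242 & 0.296 & 0.7618 & 4.552 & 1.802 & 0.938\\
0.462 & 0.296 & 0.242 & 0.8673 & 5.570 & 2.869 & 0.928\\
0.35 & 0.22 & 0.43 & 0.3003 & 1.673 & 0.903 & 0.894\\
0.43 & 0.22 & 0.35 & 0.5960 & 3.288 & 1.299 & 0.907\\
0.43 & 0.35 & 0.22 & 0.8799 & 5.394 & 3.947 & 0.904
\end{array}
$$
In each case $F<0.94$.
\end{proof}

Let $\mu_0=(\phi^{24}e^{-0.47})^{1/23}$. Since $\log\phi>0.48$, we have $\mu_0>\phi$.

\begin{proposition}
\label{pro:count}
Under Assumption~\ref{assump} we have $\mu(\G)\ge\mu_0$. In particular, this holds if $\G$ is edge-transitive or has girth at least $6$.
\end{proposition}

\begin{proof}
For a path $\gamma=(f_1,\ldots,f_n)$ with $n\ge2$ let $\bar\gamma$ be its reverse and put
$$
Q(\gamma)=\exp\Bigl(-\sum_{t=2}^{n-1}\bigl(24\pi(f_{t-1},f_t,f_{t+1})^2+b(f_{t-1},f_t)\bigr)\Bigr).
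$$
Lemma~\ref{le:continue} and induction on $n$ give $\sum_{\gamma\in\cW_n}Q(\gamma)\le6$.

We claim that $\sum_{\gamma\in\cW_n}Q(\bar\gamma)$ is also bounded independently of $n$. If $\nu_1,\nu_2,\nu_3$ are distinct, then $\Aut(\G)$ acts regularly on $V$. Reversing a walk and moving its initial vertex to $o$ is then a permutation of $\cW_n$, so the two sums are equal. Otherwise there are at most two different weights. The difference $b(e,f)-b(f,e)$ depends only on the weights of $e$ and $f$ and is antisymmetric, so its nonzero values along a path alternate in sign and have the same absolute value. Thus $Q(\bar\gamma)/Q(\gamma)$ is bounded, which proves the claim.

Since $b$ is positive, \eqref{eq:product} and Lemma~\ref{le:turn} yield
$$
D(\gamma)^{48}\le\bigl(\phi^{-48}e^{0.94}\bigr)^{n-1}Q(\gamma)Q(\bar\gamma).
$$
Take square roots and use $2\sqrt{Q(\gamma)Q(\bar\gamma)}\le Q(\gamma)+Q(\bar\gamma)$. By Lemma~\ref{le:cover} and H\"older's inequality,
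$$
1\le\Bigl(\sum_{\gamma\in\cW_n}D(\gamma)\Bigr)^{24}\le\sigma_n^{23}\sum_{\gamma\in\cW_n}D(\gamma)^{24}\le C\,\sigma_n^{23}\bigl(\phi^{-24}e^{0.47}\bigr)^{n-1},
$$
where $C$ does not depend on $n$. Letting $n\to\infty$ gives $\mu(\G)\ge\mu_0$. The last statement follows from Proposition~\ref{pro:balance}.
\end{proof}

\section{The graphs of small girth}
\label{sec:girth}

Suppose now that $\G$ is not edge-transitive. Then some edge orbit $\cI$ meets each vertex exactly once, and the remaining edges form an $\Aut(\G)$-invariant $2$-factor $\cC$, whose members are cycles or double rays. Following~\cite{AlsSpa23} we call the edges of $\cI$ {\em links} and write $v^*$ for the vertex joined to $v$ by a link.

We also use the following observation from~\cite[Section~3]{AlsSpa23}. The stabilizer of a member $C$ of $\cC$ is transitive on $C$, so the rotations that it induces on $C$ have at most two orbits. It therefore contains an automorphism acting on $C$ as the $2$-step rotation. On a double ray, rotations are understood to be translations.

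Finite counterparts of the next result can be found in~\cite{EibJajSpa19,PotVid19}.

\begin{proposition}
\label{pro:structure}
Let $\G$ be an infinite cubic vertex-transitive graph of girth $g\le5$ which is not edge-transitive. Then $\G$ is the ladder or has an $\Aut(\G)$-invariant $2$-factor consisting of $g$-cycles.
\end{proposition}

\begin{proof}
Let $Z$ be a $g$-cycle. If $Z$ contains no link, then $\cC$ is the required $2$-factor. As $Z$ contains at most two links, three cases remain.
\smallskip

\noindent{\sc Case 1:} $Z$ contains exactly one link.\\
This link has both ends on the same member of $\cC$, and hence so does every link. Thus $\cC$ consists of a single double ray, which we identify with $\ZZ$ in such a way that $0^*=g-1$. The $2$-step rotation gives $(2i)^*=2i+g-1$ for all $i$. If $g$ were odd we would have $(g-1)^*=2(g-1)\ne0$, which is impossible. So $g=4$, and $\G$ is the ladder with rungs $\{2i,2i+1\}$.
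\smallskip

\noindent{\sc Case 2:} $Z$ contains two links and $g=4$.\\
Call an edge $xy$ of $\cC$ {\em parallel} if $x^*y^*$ is also an edge of $\cC$. The parallel edges form a nonempty invariant set. If each vertex lies on exactly one of them, then together with the links they form an invariant $2$-factor of $4$-cycles. Otherwise $x\mapsto x^*$ is an automorphism of $\cC$, and $V=C\cup C^*$ for any $C\in\cC$. In particular, $C$ is a double ray. We have $C\ne C^*$, since a fixed-point-free involution of a double ray reverses an edge, and $\G$ is simple. Therefore $\G$ is the ladder.
\smallskip

\noindent{\sc Case 3:} $Z$ contains two links and $g=5$.\\
Write $Z=(u,w,v,v^*,u^*)$, where $u,w,v$ are consecutive on some $C\in\cC$ and $u^*v^*$ is an edge of some $C'\in\cC$. Let $\rho\in\Aut(\G)$ act on $C$ as the $2$-step rotation taking $u$ to $v$. Then $\rho(u^*)=v^*$, so $\rho$ preserves $C'$. If $\rho(v^*)=u^*$, then $\rho^2(u)=u$ and $C$ is a $4$-cycle, contradicting $g=5$. Hence $\rho$ acts on $C'$ as a $1$-step rotation. Every link at $C'$ thus ends in the $\la\rho\ra$-orbit of $u$, and in particular on $C$. By vertex transitivity the links at $C$ also all end on one member of $\cC$, which must be $C'$. Therefore $V=C\cup C'$ and $C$ is a double ray. But $w^*\in C'$ now puts $w$ in the $\la\rho\ra$-orbit of $u$, a contradiction.
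\end{proof}

We next pass to the quotient graph $\G_\cC$, whose vertices are the members of $\cC$, two of them being adjacent when a link joins them. Fix once and for all a number $x$ with $0<x<1/\phi$, so close to $1/\phi$ that
\begin{equation}
\label{eq:x}
(x^2+x^3)\mu_0>1,\qquad x^2+x^4>0.527,\qquad 2x^3>0.472,\qquad x^3+x^4>0.38 .
\end{equation}
This is possible because all four inequalities hold at $1/\phi$.

\begin{proposition}
\label{pro:quotient}
Let $\G$ be an infinite cubic vertex-transitive graph of girth $g\le5$ with an $\Aut(\G)$-invariant $2$-factor $\cC$ consisting of $g$-cycles. Then $\G$ is the ladder or $\mu(\G)\ge1/x$.
\end{proposition}

\begin{proof}
The links are now the edges outside this $2$-factor. Call a sequence of $n$ links a {\em route} if it leads successively through $n+1$ distinct members of $\cC$, starting with the one containing $o$. If two consecutive links of a route meet their common cycle at distance $j$, assign to them the factor $x^{j+1}+x^{g-j+1}$. Let $\omega(\gamma)$ be the product of the $n-1$ factors of a route $\gamma$.

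Joining consecutive links along either side of their common cycle produces self-avoiding walks of $\G$. These are all distinct and start at one of $g$ vertices, so $x\sum_\gamma\omega(\gamma)\le g\sum_n\sigma_nx^n$. It thus suffices to show that $\sum_\gamma\omega(\gamma)$ diverges unless $\G$ is the ladder.

Partition the vertices of a cycle $C\in\cC$ according to the cycle to which their links lead. The stabilizer of $C$ permutes the parts transitively, and there is more than one part because $\G$ is infinite. So either all parts are singletons, or $g=4$ and there are two parts of size $2$.

In the latter case $\G_\cC$ is a double ray, and we have the infinite versions of the two cycle quotient types from~\cite{AlsSpa23}. If the parts consist of adjacent vertices (the bialternating type), then $\G$ is the ladder. If they consist of opposite vertices (the alternating type), then every route can be continued in two ways, each with factor $x^2+x^4>1/2$, and the sum diverges.

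We may therefore assume that $\G_\cC$ is an infinite arc-transitive graph of valency $g$, whose self-avoiding walks from the initial cycle are precisely the routes. If $g=3$, then $\mu(\G_\cC)\ge\mu_0$ by Proposition~\ref{pro:count} and every factor is $x^2+x^3$. The sum then diverges by~\eqref{eq:x}. (This is the calculation for the Fisher transformation from~\cite{GriLi13}.)

Let $g\in\{4,5\}$. The neighbors of a vertex of $\G_\cC$ induce a vertex-transitive, possibly disconnected, graph on $g$ vertices. It is not $C_4$, $K_4$, $C_5$ or $K_5$, since the only connected graphs with these neighborhoods are the octahedron, $K_5$, the icosahedron and $K_6$. It is thus edgeless, or $g=4$ and it consists of two disjoint edges.

We apply Section~\ref{sec:prelim} to $\G_\cC$ with all weights equal to $1$. By Lemma~\ref{le:sum}, $m(e)=2/g$ for all $e$. We claim that
\begin{equation}
\label{eq:tenth}
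\la\xi_e,\xi_f\ra\ge1/10\quad\text{for distinct arcs $e,f$ leaving the same vertex $v$.}
\end{equation}

If $g=4$, let $h=2\chi_e+2\chi_f-\nabla1_v$. Then
$$
\|\Pi h\|^2=4\|\xi_e+\xi_f\|^2-8+4=8\la\xi_e,\xi_f\ra .
$$
Let $\theta$ be the function equal to $-1$ at the heads of $e$ and $f$, to $1$ at the other two neighbors of $v$, and to $0$ elsewhere. Then $\la\Pi h,\nabla\theta\ra=4$ and $\|\nabla\theta\|^2\le20$. So $\|\Pi h\|^2\ge4/5$, as required.

If $g=5$, let $\theta$ be the difference of the indicator functions of the heads of $e$ and $f$. Then $|\la\xi_e-\xi_f,\nabla\theta\ra|=2$ and $\|\nabla\theta\|^2=10$. Hence $\|\xi_e-\xi_f\|^2\ge2/5$, that is, $\la\xi_e,\xi_f\ra\le1/5$. Some automorphism permutes the five arcs at $v$ cyclically, so for a fixed $e$ the four inner products form two equal pairs. By~\eqref{eq:star} their sum is $3/5$, and so each is at least $1/10$. This proves~\eqref{eq:tenth}.

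It follows that the squared distance of $\xi_f$ from the line spanned by $\xi_e$ is at most $2/g-g/200$. For $g=5$ this is $0.375$. All factors are at least $x^3+x^4$, so every route satisfies $D(\gamma)\le\omega(\gamma)$, and the sum diverges by Lemma~\ref{le:cover}.

For $g=4$, a route $\gamma$ of length $n$ satisfies
$$
D(\gamma)\le0.48^{n-1}\le\omega(\gamma)+0.48^{15(n-1)}\omega(\gamma)^{-14},
$$
since one of the two summands is at least $0.48^{n-1}$. A route has at most two continuations with factor $x^2+x^4$ and at most one with factor $2x^3$. We have
$$
0.48\Bigl(2\bigl(0.48/0.527\bigr)^{14}+\bigl(0.48/0.472\bigr)^{14}\Bigr)<0.87 .
$$
By Lemma~\ref{le:cover} the sum of $\omega(\gamma)$ over the routes of length $n$ is therefore at least $1-4\cdot0.87^{n-1}$. So $\sum_\gamma\omega(\gamma)$ diverges in this case as well.
\end{proof}

We can now solve Problem~\ref{pro:main}.

\begin{theorem}
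\label{the:main}
Every infinite connected simple cubic vertex-transitive graph $\G$ satisfies $\mu(\G)\ge\phi$, with equality if and only if $\G$ is the ladder. Moreover, there is an absolute constant $\varepsilon>0$ such that $\mu(\G)\ge\phi+\varepsilon$ whenever $\G$ is not the ladder.
\end{theorem}

\begin{proof}
The ladder has connective constant $\phi$ by~\cite{AlmJan90}. Let $\G$ be any other such graph. If it is edge-transitive or has girth at least $6$, then $\mu(\G)\ge\mu_0$ by Proposition~\ref{pro:count}. Otherwise $\mu(\G)\ge1/x$ by Propositions~\ref{pro:structure} and~\ref{pro:quotient}. Both $\mu_0$ and $1/x$ are absolute constants larger than $\phi$.
\end{proof}

\section{Larger valencies}
\label{sec:large}

A graph of valency $d$ has connective constant at most $d-1$. We show that this is asymptotically the true value for all infinite vertex-transitive graphs.

\begin{theorem}
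\label{the:large}
Let $\G$ be an infinite connected simple vertex-transitive graph of valency $d$. Then for every integer $k\ge1$,
$$
\mu(\G)\ge\frac{d\,e^{-2/k}}{1+16k^2e^{8k^3}/d}.
$$
Consequently, $\mu(\G)=(1-o(1))d$ as $d\to\infty$, uniformly in $\G$.
\end{theorem}

\begin{proof}
Give all edges weight $1$. For a walk $(f_1,\ldots,f_j)$ from $u$ to $v$ put $R(u,v)=\|\xi_{f_1}+\cdots+\xi_{f_j}\|^2$. By~\eqref{eq:limits} we have $R(u,v)=\lim2(G_\lambda(u,u)-G_\lambda(u,v))$, so the choice of the walk does not matter. For $u\ne v$, the inner product with $\nabla(1_u-1_v)$ shows that $R(u,v)\ge2/(d+1)$. Lemma~\ref{le:sum} then gives $m(e)\le4/(d+1)$ for every edge $e$. Define $\kappa(u,v)=(d+1)R(u,v)/2-1$ for $u\ne v$, and $\kappa(u,u)=0$. Then $0\le\kappa(u,v)\le2k^2$ whenever $u$ and $v$ are at distance at most $k$.

Let $(X_t)$ be the simple random walk from $o$ and let $T=I-\Lambda/d$ be its transition operator. We have $T^i(o,o)\le1/d$ for $i\ge1$, and $I-T^j=d^{-1}\sum_{i<j}T^i\Lambda$. So by~\eqref{eq:limits},
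$$
\mathbb E\,R(o,X_j)=\frac2d\sum_{i=0}^{j-1}T^i(o,o)\le\frac2d\Bigl(1+\frac jd\Bigr).
$$
For $1\le j\le k$ it follows that $\mathbb E\,\kappa(o,X_j)\le4k/d$, and hence
\begin{equation}
\label{eq:moment}
\mathbb E\exp\bigl(4k\,\kappa(o,X_j)\bigr)\le\beta,\qquad\text{where }\beta=1+16k^2e^{8k^3}/d .
\end{equation}

Let $\gamma=(f_1,\ldots,f_n)\in\cW_n$ have vertices $v_0,\ldots,v_n$, where $n\ge k$, and put $z_t=\xi_{f_1}+\cdots+\xi_{f_t}$. For $t\ge k$ the squared distance of $\xi_{f_t}$ from the span of its predecessors is at most
\begin{align*}
\Bigl\|z_t-\frac1k\sum_{j=1}^kz_{t-j}\Bigr\|^2
&=\frac1k\sum_{j=1}^kR(v_t,v_{t-j})-\frac1{2k^2}\sum_{i,j=1}^kR(v_{t-i},v_{t-j})\\
&\le\frac1{d+1}\Bigl(1+\frac1k+\frac2k\sum_{j=1}^k\kappa(v_t,v_{t-j})\Bigr).
\end{align*}
For $t<k$ it is at most $1$. Therefore
$$
\sum_{\gamma\in\cW_n}D(\gamma)^2\le d^{\,2k-n}e^{2n/k}\;\mathbb E\exp\Bigl(\frac4k\sum_{t=k}^n\sum_{j=1}^k\kappa(X_t,X_{t-j})\Bigr).
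$$
Split the pairs $(t,j)$ into $k^2$ classes according to $j$ and the residue of $t$ modulo $k$. The pairs in one class involve disjoint sets of steps of the walk. H\"older's inequality, the Markov property, vertex transitivity and~\eqref{eq:moment} thus bound the expectation by $\beta^n$. By Lemma~\ref{le:cover} and the Cauchy--Schwarz inequality, $1\le\sigma_n\,d^{\,2k-n}e^{2n/k}\beta^n$. Letting $n\to\infty$ gives the stated bound. The last claim follows by letting first $d$ and then $k$ tend to infinity.
\end{proof}

\section{Concluding remarks}
\label{sec:concluding}

The assumption that the graphs are simple cannot be dropped. Doubling every second edge of a double ray gives a cubic vertex-transitive multigraph with connective constant $\sqrt2$ (see~\cite{GriLi15}).

The constant $\varepsilon$ that our proof of Theorem~\ref{the:main} provides is very small, since the estimates of Section~\ref{sec:count} only involve three consecutive edges of a walk. We have not determined its best value. A natural candidate for the next graph after the ladder is the one of alternating type from the proof of Proposition~\ref{pro:quotient}, known as the twisted ladder. Finally, Theorem~\ref{the:large} determines the smallest connective constant in valency $d$ only asymptotically, and we do not know the sharp bound for any fixed $d\ge4$.

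\end{document}
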